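\documentclass[onecolumn,pra,amssymb,amsmath]{revtex4-2}
\usepackage[T1]{fontenc}
\usepackage{amsthm,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\Mcl}{M_{\rm cl}}

\begin{document}
\title{Relaxation of a Mobile Ion in a Bose-Einstein Condensate at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mean field simulations indicate that an ion launched into a condensate oscillates and then settles at a nonzero momentum. We establish this behavior analytically for the nonlinear equations of motion. In one dimension, for an ion-atom potential of any strength and all but countably many gas densities, we prove that the momentum after a small kick $p_0$ converges to $(m_I/m^\star)p_0+O(p_0^2)$, where $m^\star$ is the polaron mass. At weak coupling we prove convergence for every subsonic velocity and compute how the limit depends on the preparation. In three dimensions we prove the same law for the drift velocity over arbitrarily long times, and we bound the residual oscillations in mean square. In both dimensions the oscillations are present at first order in the kick. We obtain their frequency, and a criterion for the ion to reverse its motion, from the static density profile.
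\end{abstract}
\maketitle

\section{Introduction}

An ion in an ultracold Bose gas attracts many atoms and can become several times heavier than the bare particle~\cite{Tomza,Grusdt}. Its motion is therefore a natural test of polaron dynamics beyond perturbation theory. The basic questions are whether the ion reaches a steady velocity, what that velocity is, and how it is approached.

Wysocki, Tylutki and Jachymski~\cite{WTJ} addressed them by simulating the Gross-Pitaevskii equation (GPE) in the frame of the ion. They found a nonzero stationary momentum, which is larger for an initially dressed ion than for a bare one. They also found damped oscillations, which they attributed to nonlinear effects. A sequel~\cite{WCTJ} modeled the oscillations by a damped oscillator with fitted parameters and left their calculation open. Majumdar and Petkovi\'c~\cite{MP1,MP2} treated contact impurities in one dimension, where the stationary states are explicit but the final velocity is obtained numerically.

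Less is known about the limit of infinite time. Fr\"ohlich and Gang~\cite{FG} proved that the velocity of a subsonic particle converges in three dimensions, assuming weak coupling and a \emph{linear} equation for the condensate (see also~\cite{Leger}). For quantum fluids there is a rigorous bound on the velocity loss~\cite{Lych}, and the final velocity is known in an integrable fermionic model~\cite{GL}. In linear response, the polaron sum rule suggests that a fraction $m_I/m^\star$ of the velocity survives~\cite{Devreese}. Linear response does not control a nonlinear system at infinite time, however, and it does not by itself exclude undamped oscillations.

Here we keep the full nonlinearity and allow an arbitrarily large deformation of the gas. Our main result is that the one-dimensional polaron is asymptotically stable, with a final momentum fixed by the effective mass. To our knowledge this is the first proof that the velocity of a particle coupled to the nonlinear GPE converges. We also prove a drift law valid for all times in three dimensions, and a quantitative description of the oscillations.

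Section~\ref{sec:system} defines the model, and Sec.~\ref{sec:results} states the results. Section~\ref{sec:disc} relates them to the simulations and lists their limits, and Sec.~\ref{sec:concl} summarizes. The proofs are in the Appendices.

\section{The system}\label{sec:system}

An ion of mass $m_I$ moves through an infinite gas of bosons of mass $m_B$, density $n_0$ and contact coupling $g>0$, in dimension $d=1$ or $3$. As in Ref.~\cite{WTJ}, the ion-atom potential is
\begin{equation}
V(x)=-\frac{C_4}{(|x|^2+b^2)^2},\qquad C_4,b>0,
\end{equation}
and the mean field approximation is made after the Lee-Low-Pines transformation~\cite{LLP,Gross}. We set $\hbar=m_r=gn_0=1$, where $m_r$ is the reduced mass, and measure $\psi$ in units of $\sqrt{n_0}$. The speed of sound of the model is then $1$. For motion along $x_1$ with velocity $v=p_I/m_I$, the equations of Ref.~\cite{WTJ} become
\begin{equation}\label{gpe}
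i\partial_t\psi=-\tfrac12\nabla^2\psi+(V+|\psi|^2-1)\psi+iv\,\partial_1\psi,\qquad
M\dot v=\int |\psi|^2\,\partial_1V .
\end{equation}
Here
\[
M=\frac{m_I}{m_rn_0\xi^d},\qquad \xi=\frac{\hbar}{\sqrt{m_rgn_0}} .
\]
At fixed reduced potential, a small $M$ means many atoms per healing volume. The variant of the model with $m_B$ in place of $m_r$~\cite{MP1} has the same dimensionless form. The conserved energy is
\[
E=\tfrac12Mv^2+\int\Big[\tfrac12|\nabla\psi|^2+V(|\psi|^2-1)+\tfrac12(|\psi|^2-1)^2\Big].
\]
We write $\phi>0$ for the ground state, $n_s=\phi^2$ for its density and $E_0$ for its energy.

The two protocols of Ref.~\cite{WTJ} start from $v(0)=v_0=p_0/m_I$. In the \emph{kick}, $\psi(0)=\phi$. In the \emph{quench}, $\psi(0)=1$. Throughout, $\psi(0)-1$ belongs to every Sobolev space $H^k$, so the solution is smooth and global (Appendix~\ref{app:static}). Constants $c,C>0$ may depend on the fixed parameters of the model, but never on time.

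\section{Results}\label{sec:results}

The effective mass, defined by the curvature of the dispersion relation, is determined by the static density~\cite{Gross,HPP}. One has $m^\star/m_I=M^\star/M$, with
\begin{equation}\label{mass}
M^\star-M=\sup_{\theta\in C_c^\infty}\int\Big[2(n_s-1)\partial_1\theta-n_s|\nabla\theta|^2\Big].
\end{equation}
In one dimension the supremum equals $\int(n_s-1)^2/n_s$.

Relaxation could be obstructed by an undamped localized mode of the linearized ion-gas system. Let $\cX$ be the set of values of $M$ for which such a mode exists, at given $d$, $C_4$ and $b$. Lemma~\ref{lem:spec} defines this set precisely and shows that it is \emph{at most countable}, however deep the potential.

\subsection{One dimension}

Write $n=|\psi|^2$, and let $w$ be the gradient of the phase. The conserved momentum is $P=Mv+\int(n-1)w$. It equals $Mv_0$ in both protocols. The density of the polaron moving steadily with velocity $u$ is denoted by $n_u$ and is constructed in Appendix~\ref{app:1d}.

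\begin{theorem}[Arbitrary coupling]\label{thm:1d}
Let $d=1$, let $C_4,b>0$ be arbitrary, and let $M\notin\cX$. There are $\delta_0,C>0$ with the following property. For every solution of Eq.~\eqref{gpe} with $E-E_0=\delta^2\le\delta_0^2$, the limit $v_\infty=\lim_{t\to\infty}v(t)$ exists, the density converges locally uniformly to $n_{v_\infty}$, and $|v_\infty-P/M^\star|\le C\delta^2$. In particular, after a small kick,
\begin{equation}\label{law}
\lim_{t\to\infty}p_I(t)=\frac{m_I}{m^\star}\,p_0+O(p_0^2).
\end{equation}
\end{theorem}

The ratio $m^\star/m_I$ may be arbitrarily large. The proof shows that the excitation energy near the ion is integrable in time. If the required bound failed, time averaging would produce an undamped localized mode, which $M\notin\cX$ rules out.

At weak coupling the velocity need not be small, no value of $M$ is excluded, and both protocols can be treated. Let
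\[
\hat V(k)=-\frac{\pi C_4}{2b^3}(1+b|k|)e^{-b|k|},\qquad D_u(k)=1-u^2+\frac{k^2}{4}.
\]

\begin{theorem}[Arbitrary subsonic velocity]\label{thm:weak}
Let $d=1$, and fix $M,b>0$ and $|v_0|<1$. If $C_4$ is small enough, then in both protocols $v(t)$ converges and the density tends locally uniformly to $n_{v_\infty}$. The limits are
\begin{align}
v_\infty^{\rm quench}&=v_0-\frac{2v_0}{M}\int\frac{dk}{2\pi}\frac{|\hat V|^2}{D_{v_0}^2}+O(C_4^3),\label{vq}\\
v_\infty^{\rm kick}&=v_\infty^{\rm quench}+\frac{v_0}{M}\int\frac{dk}{2\pi}\frac{|\hat V|^2}{D_{v_0}D_0}+O(C_4^3).\label{vk}
\end{align}
\end{theorem}

The limit $t\to\infty$ is taken before the expansion in $C_4$. The last integral is positive, so the initially dressed ion keeps more of its momentum, as observed in Ref.~\cite{WTJ}.

\subsection{Three dimensions}

\begin{theorem}\label{thm:3d}
Let $d=3$, let $C_4,b,M>0$ be arbitrary, and consider a kick with $|v_0|\le1$. For every time interval $I$, however long or late,
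\begin{equation}\label{drift}
\left|\frac1{|I|}\int_Iv\,dt-\frac{m_I}{m^\star}v_0\right|\le C\left(\frac{|v_0|}{|I|}+v_0^2\right).
\end{equation}
If also $M\notin\cX$, then for each $\epsilon>0$ there are $\delta_0,T_0>0$ such that
\begin{equation}\label{rms}
\frac1{|I|}\int_I\Big(v-\frac{m_I}{m^\star}v_0\Big)^2dt\le\epsilon^2v_0^2
\qquad\text{whenever } |v_0|\le\delta_0,\ |I|\ge T_0 .
\end{equation}
\end{theorem}

Thus a gently kicked ion drifts forever, whatever the strength of the potential. Equation~\eqref{rms} shows that this drift does not hide a persistent oscillation of comparable size.

\subsection{Oscillations}

The static density defines a spring constant, a cloud mass and a frequency:
\begin{equation}\label{Omega}
\kappa=\int n_s\,\partial_1^2V>0,\qquad
\Mcl=\frac{\kappa^2}{\int n_s|\nabla\partial_1V|^2},\qquad
\Omega^2=\kappa\Big(\frac1M+\frac1{\Mcl}\Big).
\end{equation}

\begin{theorem}\label{thm:osc}
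Let $d=1$ or $3$, and let $C_4,b,M>0$ be arbitrary. For the kick, $R(t)=\lim_{v_0\to0}v(t)/v_0$ exists, and
\begin{equation}\label{osc}
(-1)^jR(j\pi/\Omega)\ \ge\ 1-\frac{2j^2M}{M+\Mcl},\qquad j=1,2,\dots
\end{equation}
Hence, if $\Mcl>(2j^2-1)M$, the solution of Eq.~\eqref{gpe} reverses its direction at least $j$ times after every sufficiently small nonzero kick. Moreover $|R|\le1$, and $R(t)\to m_I/m^\star$ as $t\to\infty$ if $M\notin\cX$.
\end{theorem}

For $j=1$ the bound reads $R(\pi/\Omega)\le(M-\Mcl)/(M+\Mcl)$. Two masses $M$ and $\Mcl$ joined by a spring $\kappa$, as in Feynman's model of the polaron~\cite{Feynman}, attain equality. The ion therefore recoils at least as strongly as this model predicts.

\section{Discussion}\label{sec:disc}

Reference~\cite{WTJ} computed the effective mass and the stationary momentum as separate observables. Equations~\eqref{law} and \eqref{drift} show that for small kicks they carry the same information. The surviving fraction of the velocity measures $m_I/m^\star$, and no adiabatic preparation is needed.

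Theorem~\ref{thm:osc} shows that reversal of the motion requires neither a large kick nor a two-body bound state. The quantities $\kappa$ and $\Mcl$ do not depend on $M$, so every $C_4>0$ gives arbitrarily many reversals once $n_0\xi^d$ is large enough. For $\Mcl\gg M$, the fraction of the amplitude lost in the first period is at most $8M/\Mcl$.

For a shallow potential $\kappa\propto C_4^2$ to leading order, so $\Omega\simeq\sqrt{\kappa/M}$ is linear in $C_4$ in this regime. This is consistent with the linear growth of the frequency, and its independence of $p_0$, found numerically for the quench in Ref.~\cite{WCTJ}. The oscillations of fast heavy impurities in Ref.~\cite{MP2} involve a trapped depletion cloud and are a different effect.

The results have the following limits.
\begin{itemize}
\item The threshold $\delta_0$ comes from a compactness argument and is not explicit. We do not claim that it covers the strong kicks simulated in Ref.~\cite{WTJ}.
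\item In three dimensions we do not prove pointwise convergence of $v(t)$ for the nonlinear equation.
\item We do not know whether $\cX$ is empty.
\item Supersonic ions, quenches at strong coupling and corrections to mean field theory are not treated.
\end{itemize}

\section{Conclusions}\label{sec:concl}

Within the nonlinear mean field theory, a weakly kicked ion keeps the fraction $m_I/m^\star$ of its momentum at any coupling strength. In one dimension this is a true long-time limit outside a countable set of densities. In three dimensions it is the drift velocity at every density. The transient oscillations are those of the ion against its cloud, and two integrals of the static density control them. Pointwise convergence in three dimensions would need an estimate on the outgoing sound to replace Eq.~\eqref{morawetz} below.

\appendix

\section{The ground state and the energy}\label{app:static}

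We write $\jx=(1+|x|^2)^{1/2}$, and $\langle\cdot,\cdot\rangle$ for the $L^2$ product.

The constants $1$ and $(1+C_4/b^4)^{1/2}$ are a subsolution and a supersolution of $-\frac12\nabla^2\phi+(V+\phi^2-1)\phi=0$. Monotone iteration gives a smooth radial solution between them. Since $\phi(\phi+1)\ge2$, it satisfies $(2-\frac12\nabla^2)(\phi-1)\le|V|\phi$. Hence $0\le\phi-1\le C\jx^{-4}$, and elliptic estimates give the same decay for all derivatives.

Define
\[
L_-=-\tfrac12\nabla^2+V+n_s-1,\qquad L_+=L_-+2n_s .
\]
The equation for $\phi$ and its derivative give
\begin{equation}\label{Lid}
L_-(\phi f)=-\frac{1}{2\phi}\nabla\cdot(n_s\nabla f),\qquad L_+\partial_1\phi=-\phi\,\partial_1V .
\end{equation}
In particular $L_-\ge0$ and $L_+\ge2$. For $\psi=\phi W$ and $\rho=|W|^2-1$, an integration by parts gives the Lassoued-Mironescu splitting~\cite{LM}
\begin{equation}\label{split}
E-E_0=\tfrac12Mv^2+\tfrac12\int\big(n_s|\nabla W|^2+n_s^2\rho^2\big),
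\end{equation}
which confirms that $\phi$ is the ground state.

In the laboratory frame, Eq.~\eqref{gpe} is an $H^1$-subcritical Schr\"odinger equation for $\psi-1$, smoothly coupled to Newton's equation. The standard local theory applies, including persistence of regularity and smooth dependence on the data~\cite{Cazenave}. The energy bounds $v$, $\|\nabla\psi\|_2$ and $\||\psi|^2-1\|_2$, and $\frac{d}{dt}\|\psi-1\|_2\le\|V+|\psi|^2-1\|_2$. Solutions are therefore global.

\section{Absence of undamped modes}\label{app:spec}

For $\psi=\phi+a+i\tilde a$ with real $a,\tilde a$, the linearization of Eq.~\eqref{gpe} is
\begin{equation}\label{lin}
\partial_ta=L_-\tilde a+v\,\partial_1\phi,\qquad \partial_t\tilde a=-L_+a,\qquad M\dot v=-2\langle L_+\partial_1\phi,a\rangle .
\end{equation}
Put $q=\sqrt2L_+^{1/2}a$ and $s=\sqrt2L_+^{1/2}\partial_1\phi$. Then
\begin{equation}\label{wave}
\ddot q=-\cA_Mq,\qquad M\dot v=-\langle s,q\rangle,\qquad
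\cA_M=\cA+M^{-1}|s\rangle\langle s|,\qquad \cA=L_+^{1/2}L_-L_+^{1/2}.
\end{equation}
Both operators are nonnegative and self-adjoint with domain $H^4$. Let $F(z)=\langle s,(\cA-z)^{-1}s\rangle$. The resolvent identity gives
\begin{equation}\label{FM}
F_M(z):=\langle s,(\cA_M-z)^{-1}s\rangle=\frac{MF(z)}{M+F(z)} .
\end{equation}

\begin{lemma}\label{lem:spec}
The set $\cX=\{M>0:\cA_M\text{ has an eigenvalue}\}$ is at most countable. For $M\notin\cX$, the spectral measure of $s$ with respect to $\cA_M$ is absolutely continuous.
\end{lemma}

The first step of the proof is a sign argument of the kind used for solitons in Refs.~\cite{Perelman,CGP}. The others use complex scaling~\cite{AC} and the theory of rank-one perturbations~\cite{SW}.

\begin{proof}
\emph{Step 1: $\cA$ has no eigenvalue.} By Eq.~\eqref{Lid}, $L_-$ has no kernel in $L^2$, so neither has $\cA$. Suppose $\cA q=\omega^2q$ with $\omega>0$ and real $q\ne0$. Set $\phi f_1=L_+^{-1/2}q$ and $\phi f_2=-\omega^{-1}L_+^{1/2}q$. These functions are smooth and square integrable, and
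\[
\nabla\cdot(n_s\nabla f_1)=4n_s^2f_1+2\omega n_sf_2,\qquad \nabla\cdot(n_s\nabla f_2)=2\omega n_sf_1 .
\]
For $d=3$, take a nonzero component of angular momentum $l$. For $d=1$, put $r=x$ and $l=0$. With $G=r^{d-1}n_s$,
\begin{equation}\label{ode}
(Gf_1')'=G\Big[\Big(4n_s+\frac{l(l+1)}{r^2}\Big)f_1+2\omega f_2\Big],\qquad
(Gf_2')'=G\Big[\frac{l(l+1)}{r^2}f_2+2\omega f_1\Big].
\end{equation}
Near $r=+\infty$, the system for $G^{1/2}f_i$ is an integrable perturbation of a system with constant coefficients. The latter has four distinct exponents $\pm k_+$ and $\pm ik_-$, where $k_\pm^2=2\sqrt{1+\omega^2}\pm2$. By Levinson's theorem (Ref.~\cite{CL}, Chap.~3, Sec.~8), there is a basis of solutions asymptotic to these exponentials, together with their derivatives.

A square integrable solution must be a multiple of the one with exponent $-k_+$, for which $f_2/f_1\to2\omega/k_+^2>0$. After a change of sign, $f_i>0$ and $f_i'<0$ at large $r$. Now decrease $r$. While both $f_i$ are positive, the right sides of Eq.~\eqref{ode} are positive. Hence $Gf_i'$ becomes more negative and $f_i$ grows. Positivity therefore persists, and $Gf_i'\le-c<0$ for all smaller $r$. For $d=3$ this makes $f_i$ singular at the origin. For $d=1$ it prevents decay at $-\infty$. Both are contradictions.

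\emph{Step 2: $F$ continues meromorphically across $(0,\infty)$.} For any $k\ge2$, the function $V(e^\theta x)$ is analytic in $\theta$ near $0$ with values in $H^k$. For real $\theta$, the function $\phi(e^\theta x)$ solves the dilated ground state equation. Since $L_+:H^{k+2}\to H^k$ is invertible, the analytic implicit function theorem extends $\phi(e^\theta x)-1$ analytically to small complex $\theta$.

The dilation $H_\theta$ of $L_-L_+$ is then an analytic family. It is a relatively compact perturbation of a constant coefficient operator whose spectrum is the curve $\{p(p+2):p\in e^{-2\theta}[0,\infty)\}$. For real $\theta$ and $z$ near $-1$, a change of variables gives
\[
F(z)=2e^{d\theta}\int(L_+\partial_1\phi)_\theta\,(H_\theta-z)^{-1}(\partial_1\phi)_\theta ,
\]
where the subscript denotes dilation. By analyticity this also holds for $\theta=i\tau$ with small $\tau>0$. The curve then lies in the lower half plane, apart from its endpoint $0$. By the analytic Fredholm theorem, the right side is meromorphic in $z$ off the curve.

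\emph{Step 3.} A pole of $F$ on $(0,\infty)$ would be an atom of the spectral measure of $s$ for $\cA$. Step 1 excludes atoms, including one at $0$. The measure therefore has a real-analytic density $\varrho$ on $(0,\infty)$. Since $s\ne0$, this density is not identically zero, and its zeros are countable.

Suppose $\cA_Mq=\lambda q$ with $q\neq0$. Then $\lambda>0$ and $(\cA-\lambda)q=-\langle s,q\rangle s/M$, where $\langle s,q\rangle\ne0$ by Step 1. Consequently
\[
\int\frac{\varrho(\lambda')\,d\lambda'}{(\lambda'-\lambda)^2}<\infty,\qquad M=-\int\frac{\varrho(\lambda')\,d\lambda'}{\lambda'-\lambda}.
\]
The first relation forces $\varrho(\lambda)=0$. The second assigns at most one $M$ to each zero. Thus $\cX$ is at most countable. Finally, $F_M$ is meromorphic across $(0,\infty)$ by Eq.~\eqref{FM}. For $M\notin\cX$ its measure has no atoms, so it is absolutely continuous.
\end{proof}

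The next two lemmas carry this information over to nonlinear solutions. They are in the spirit of the RAGE theorem~\cite{RS} and of contradiction arguments based on defect measures~\cite{Burq}.

\begin{lemma}\label{lem:avg}
Let $z_j(t)$, $t\in I_j$, take values in a separable Hilbert space. Let $\lambda_j>0$, and suppose that $\lambda_j^{-1}\int_{I_j}\|z_j\|^2dt$ is bounded. Along a subsequence, there are vectors $z^k$ with $\sum_k\|z^k\|^2<\infty$ such that
\[
\sum_kQ(z^k)\le\liminf_j\lambda_j^{-1}\int_{I_j}Q(z_j)\,dt
\]
for every bounded nonnegative quadratic form $Q$. For every compact form, the averages converge to the left side.
\end{lemma}

\begin{proof}
The operators $\lambda_j^{-1}\int|z_j\rangle\langle z_j|dt$ are positive and bounded in the trace class, which is the dual of the compact operators. Take a weak-$*$ limit and diagonalize it as $\sum_k|z^k\rangle\langle z^k|$. This proves the claim for compact forms. A bounded nonnegative form is an increasing limit of forms of finite rank, which gives the inequality.
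\end{proof}

Let $\cT=L_+\big(L_-+\frac2M|\partial_1\phi\rangle\langle\partial_1\phi|\big)$, and write $a_f=\langle f,a\rangle$. Equation~\eqref{lin} implies $\ddot a_f=-a_{\cT f}$.

\begin{lemma}\label{lem:rigid}
Let $M\notin\cX$, and let $a^k$ be real functions with $\sum_k\|a^k\|_{H^1}^2<\infty$. Suppose that
\begin{equation}\label{comm}
\sum_k\big(a^k_f\,a^k_{\cT g}-a^k_{\cT f}\,a^k_g\big)=0\qquad\text{for all real } f,g\in C_c^\infty .
\end{equation}
Then every $a^k$ vanishes.
\end{lemma}

\begin{proof}
Since $\cT:H^3\to H^{-1}$ is bounded, Eq.~\eqref{comm} extends to $f,g\in H^3$. The operator $\gamma=\sum_k|L_+^{1/2}a^k\rangle\langle L_+^{1/2}a^k|$ is positive and of trace class on $L^2$. Take $f=L_+^{1/2}f_0$ and $g=L_+^{1/2}g_0$ with $f_0,g_0\in H^4$. Then $\langle f_0,\gamma\cA_Mg_0\rangle=\langle\cA_Mf_0,\gamma g_0\rangle$, so $\gamma$ commutes with $\cA_M$ and with its resolvent. If $\gamma\ne0$, it has a nonzero eigenvalue with a finite-dimensional eigenspace. That space is invariant under the resolvent and so contains an eigenvector of $\cA_M$. This contradicts $M\notin\cX$.
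\end{proof}

\section{Relaxation in one dimension}\label{app:1d}

We prove Theorems~\ref{thm:1d} and \ref{thm:weak} together. For Theorem~\ref{thm:1d} put $\varepsilon=1$ and $u_*=0$. For Theorem~\ref{thm:weak} put $\varepsilon=\delta=C_4$ and $u_*=v_0$; there the constants do not depend on $C_4$.

We use a localized momentum in hydrodynamic variables, as was done for dark solitons in Refs.~\cite{BGS,HM}. The use of virial estimates and of linear rigidity in stability proofs goes back to Refs.~\cite{MM,KMM}.

\subsection{Moving polarons and the decomposition}

As long as $\psi$ has no zeros, Eq.~\eqref{gpe} is equivalent to
\begin{equation}\label{hydro}
\partial_tn=-[n(w-v)]',\qquad
\partial_tw=-\Big[\tfrac12w^2-vw+n+V-\frac{(\sqrt n)''}{2\sqrt n}\Big]',\qquad M\dot v=\int nV' .
\end{equation}
A steady state of velocity $u$ has $w_u=u(1-1/n_u)$, where $f=\sqrt{n_u}$ solves
\[
-\tfrac12f''+\big[V+f^2-1+\tfrac12u^2(f^{-4}-1)\big]f=0 .
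\]
We apply the implicit function theorem among even $f$ for which $\jx^4(f-1)$, $\jx^4f'$ and $\jx^4f''$ are bounded and continuous. For Theorem~\ref{thm:1d} the linearization at $(u,f)=(0,\phi)$ is $L_+$. It is an injective compact perturbation of the isomorphism $2-\frac12\partial_x^2$, hence invertible. For Theorem~\ref{thm:weak} the linearization at $(C_4,u,f)=(0,v_0,1)$ is the isomorphism $2(1-v_0^2)-\frac12\partial_x^2$.

We obtain a smooth family for $u$ near $u_*$, with
\begin{equation}\label{prof}
|n_u-1|+|n_u'|+|n_u''|+|\partial_un_u|+|w_u|+|w_u'|+|\partial_uw_u|\le C\varepsilon\jx^{-4}.
\end{equation}
The force $\int n_uV'$ vanishes by parity. The momentum is $P_u=Mu+u\int(n_u-1)^2/n_u$. For Theorem~\ref{thm:1d} this gives $P_u=M^\star u+O(u^3)$. For Theorem~\ref{thm:weak}, the Fourier transform of $n_u-1$ is $-\hat V/D_u+O(\varepsilon^2)$ in $L^2$, and the same holds for $n_s-1$ with $u=0$.

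The solution stays close to this family:
\begin{equation}\label{orb}
\|n-n_{u_*}\|_{H^1}+\|w-w_{u_*}\|_2+|v-u_*|\le C\delta\qquad\text{for all }t.
\end{equation}
For Theorem~\ref{thm:1d} this follows from Eq.~\eqref{split} and $\|\rho\|_\infty^2\le4\|W\|_\infty\|\rho\|_2\|W'\|_2$. For Theorem~\ref{thm:weak} we use the conserved quantity
\[
E-v_0P+\tfrac12Mv_0^2=\tfrac12M(v-v_0)^2+\int\Big[\tfrac12nw^2-v_0(n-1)w+\tfrac12(n-1)^2+\frac{n'^2}{8n}+V(n-1)\Big],
\]
whose initial value is $O(\varepsilon^2)$. Let $Z=|v-v_0|+\|n-1\|_{H^1}+\|w\|_2$. Since $|v_0|<1$, the right side is at least $cZ^2-C\varepsilon Z$ while $Z$ is small. Continuity in time gives $Z\le C\varepsilon$. In both cases $\psi$ never vanishes.

Now write $\eta=n-n_u$, $\zeta=w-w_u$ and $y=v-u$. We fix $u=u(t)$ by the condition
\begin{equation}\label{orth}
My+\int\big[(n_u-1)\zeta+w_u\eta\big]=0 .
\end{equation}
The left side is $O(\delta)$ at $u=u_*$, and its $u$-derivative is close to $-\partial_uP_u\ne0$. Hence $u(t)$ is well defined and $C^1$, and $|u-u_*|+|y|+\|\eta\|_{H^1}+\|\zeta\|_2\le C\delta$. Condition~\eqref{orth} removes the linear term from the momentum:
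\begin{equation}\label{Psplit}
P=P_u+\int\eta\zeta .
\end{equation}
For $z=(\eta,\zeta,y)$ and $\Lambda\ge1$ we define the local norms
\[
N_\Lambda^2=y^2+\int\frac{\eta^2+\eta'^2+\zeta^2}{1+x^2/\Lambda^2},\qquad N=N_1 .
\]

\subsection{The localized momentum}

Let $\nu=n_u'/n_u$ and $\vartheta=\eta'-\nu\eta$. The density $e=\eta^2+\zeta^2+\vartheta^2$ is comparable to $\eta^2+\zeta^2+\eta'^2$. Introduce
\[
h(x,\eta,\eta',\zeta)=\tfrac12n\zeta^2+(w_u-v)\eta\zeta+\tfrac12\eta^2+\frac{\vartheta^2}{8n},\qquad n=n_u(x)+\eta .
\]
The last term is exactly $n'^2/8n$ minus its first-order Taylor polynomial at $n_u$. Denote partial derivatives of $h$ by subscripts, and put $J=h_\zeta$ and $B=h_\eta-(h_{\eta'})'$. Subtracting the steady equations from Eq.~\eqref{hydro} gives
\begin{equation}\label{pert}
\partial_t\eta=-J'+yn_u'-\dot u\,\partial_un_u,\qquad
\partial_t\zeta=-B'+yw_u'-\dot u\,\partial_uw_u,\qquad
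M\dot y=\int\eta V'-M\dot u .
\end{equation}
By the chain rule, $\zeta J'+\eta B'=(\zeta J+\eta B+\eta'h_{\eta'}-h)'+h_x$, where $h_x$ is the derivative in the explicit $x$ dependence. For $\Phi\in W^{2,\infty}$ we obtain the exact identity
\begin{equation}\label{virial}
\frac{d}{dt}\int\Phi\eta\zeta=\int\Big[\Phi'\mathcal F+\Phi''\frac{\eta\vartheta}{4n}-\Phi h_x\Big]
+y\int\Phi(n_u'\zeta+w_u'\eta)-\dot u\int\Phi(\zeta\,\partial_un_u+\eta\,\partial_uw_u).
\end{equation}
Here $\mathcal F=\zeta h_\zeta+\eta h_\eta+2\eta'h_{\eta'}-h$. Explicitly,
\begin{align*}
\mathcal F&=\tfrac12(n+\eta)\zeta^2+(w_u-v)\eta\zeta+\tfrac12\eta^2+\frac{3n-\eta}{8n^2}\vartheta^2+\frac{\nu\eta\vartheta}{4n},\\
h_x&=\tfrac12n_u'\zeta^2+w_u'\eta\zeta-\frac{n_u'\vartheta^2}{8n^2}-\frac{\nu'\eta\vartheta}{4n}.
\end{align*}
For small $\delta$ we have $|w_u-v|\le1-c$ and $n\geq1-C\delta$. Therefore
\begin{equation}\label{Fbound}
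\mathcal F\ge ce-C\nu^2\eta^2,\qquad |h_x|\le C\varepsilon\jx^{-4}e .
\end{equation}
Differentiating Eq.~\eqref{Psplit} and using Eq.~\eqref{virial} with $\Phi=1$ gives
\begin{equation}\label{udot}
|\dot u|\le C\varepsilon N^2 .
\end{equation}

In both cases we shall prove
\begin{equation}\label{goal}
\int_0^\infty N^2\,dt\le C\delta^2 .
\end{equation}
This implies convergence, as follows. By Eq.~\eqref{udot}, $u(t)$ has a limit $v_\infty$, and
\begin{equation}\label{uvar}
|v_\infty-u(0)|\le C\varepsilon\delta^2 .
\end{equation}
The functions $y(t)$ and $\int f\eta$, for $f\in C_c^\infty$, are square integrable in time. Their derivatives are bounded by Eq.~\eqref{pert}, so they tend to zero. Thus $v\to v_\infty$. Since $\eta$ is bounded in $H^1$, it tends to zero locally uniformly.

\subsection{Proof of Theorem~\ref{thm:weak}}

Take $\Phi=\Lambda\arctan(x/\Lambda)$, for which $|\Phi''|\le\Phi'/\Lambda$. Fix $\Lambda$ so large that the $\Phi''$ term in Eq.~\eqref{virial} is absorbed by $c\Phi'e$. Equation~\eqref{orth} gives $|y|\le C\varepsilon N$. All other terms are $O(\varepsilon N^2)$ by Eqs.~\eqref{prof}, \eqref{Fbound} and \eqref{udot}. For small $\varepsilon$ we get $\frac{d}{dt}\int\Phi\eta\zeta\ge cN^2$. Since $|\int\Phi\eta\zeta|\le C\delta^2$, Eq.~\eqref{goal} follows.

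By Eq.~\eqref{uvar}, $v_\infty=u(0)+O(\varepsilon^3)$. At $t=0$ we have $\zeta=-w_u$, so Eq.~\eqref{orth} reads
\[
M\big(v_0-u(0)\big)=\int w_u\big[2(n_u-1)-(n|_{t=0}-1)\big].
\]
Thus $u(0)=v_0+O(\varepsilon^2)$, and $w_u=v_0(n_{v_0}-1)+O(\varepsilon^2)$ in $L^2$. The initial density is $1$ for the quench and $n_s$ for the kick. Plancherel's formula now gives Eqs.~\eqref{vq} and \eqref{vk}. \qed

\subsection{Proof of Theorem~\ref{thm:1d}}

\emph{Step 1: reduction to a bounded region.} The term $\Phi h_x$ is no longer small, so we use a weight that grows quickly across the cloud. For $K\ge1$ and $\Lambda\ge e^{K\pi/2}$, let
\[
\Theta=x\,e^{K\arctan|x|},\qquad \Phi=\Lambda\arctan(\Theta/\Lambda).
\]
We have $|\Theta|/\Theta'\le\jx^2/K$ and $1+\Theta^2/\Lambda^2\le\jx^2$. Hence $|\Phi|\jx^{-4}\le\Phi'/K$. Fix $K$ so large that $|\Phi h_x|\le\frac12c\,\Phi'e$, with $c$ as in Eq.~\eqref{Fbound}. With constants independent of $\Lambda$, we also have
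\[
|\Phi|\le C|x|,\qquad |\Phi''|\le C\jx^{-1}\Phi',\qquad c\le(1+x^2/\Lambda^2)\,\Phi'\le C .
\]
The last two terms of Eq.~\eqref{virial} are bounded by $C|y|(\int\Phi'e)^{1/2}$ and $C\delta N^2$. Young's inequality gives, for small $\delta$,
\[
\frac{d}{dt}\int\Phi\eta\zeta\ge c\int\Phi'e-C\int\jx^{-2}\Phi'\eta^2-Cy^2 .
\]
Outside a fixed interval $|x|\le x_0$, the second term is absorbed by the first. Set $Y^2=y^2+\int_{|x|\le x_0}\eta^2$ and integrate in time:
\begin{equation}\label{morawetz}
\int_0^TN_\Lambda^2\,dt\le C\Lambda\delta^2+C\int_0^TY^2dt .
\end{equation}
Both $C$ and $x_0$ are independent of $\Lambda$, of $T$ and of the solution.

\emph{Step 2: time averaging.} We claim that $\int_0^\infty Y^2dt\le C\delta^2$ for all solutions with $\delta$ small enough. Otherwise there are solutions $z_j$ with $\delta_j\to0$, and finite times $T_j$, such that
\[
\lambda_j:=\int_0^{T_j}Y(z_j)^2dt>j\,\delta_j^2 .
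\]
By Eq.~\eqref{morawetz}, Lemma~\ref{lem:avg} applies in the Hilbert space with norm $N$. It yields vectors $z^k=(\eta^k,\zeta^k,y^k)$. The form $Y^2$ is compact by Rellich's theorem, so
\begin{equation}\label{nonzero}
\sum_kY(z^k)^2=1 .
\end{equation}
For each fixed $\Lambda$ the term $C\Lambda\delta_j^2/\lambda_j$ tends to zero. Hence $\sum_kN_\Lambda(z^k)^2\le C$ uniformly in $\Lambda$. Letting $\Lambda\to\infty$ removes the weight:
\begin{equation}\label{finite}
\sum_k\big(\|\eta^k\|_{H^1}^2+\|\zeta^k\|_2^2+|y^k|^2\big)<\infty .
\end{equation}

\emph{Step 3: the limit vanishes.} Put $a=\eta/2\phi$. For $f\in C_c^\infty$ define
\[
\pi_f=\tfrac12\int n_s(f/\phi)'\zeta+y\langle f,\phi'\rangle .
\]
At $u=0$ and $z=0$, the linear parts of $J$ and $B$ are $n_s\zeta$ and $\phi^{-1}L_+a$. The functions $h_\zeta$, $h_\eta$ and $h_{\eta'}$ differ from their linear parts by $O(\delta\sqrt e+e)$. On a compact set this error has $L^1$ norm $O(\delta N)$. Equations~\eqref{pert}, \eqref{udot} and \eqref{Lid} therefore give
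\[
\dot a_f=\pi_f+O(\delta N),\qquad \dot\pi_f=-a_{\cT f}+O(\delta N).
\]
The functionals $a_f$, $\pi_f$ and $a_{\cT f}$ are $O(N)$, because $\cT f=O(\jx^{-5})$. It follows that
\begin{align*}
\tfrac{d}{dt}(a_f\pi_g-a_g\pi_f)&=a_{\cT f}\,a_g-a_f\,a_{\cT g}+O(\delta N^2),\\
\tfrac{d}{dt}(a_f\pi_f)&=\pi_f^2-a_f\,a_{\cT f}+O(\delta N^2).
\end{align*}
Integrate over $[0,T_j]$ and divide by $\lambda_j$. The boundary terms are $O(1/j)$ and the errors are $O(\delta_j)$. The remaining forms have finite rank, so they pass to the limit.

The first identity gives Eq.~\eqref{comm}. By Eq.~\eqref{finite} and Lemma~\ref{lem:rigid}, every $\eta^k$ vanishes. The second identity then gives $\pi_f(z^k)=0$ for all $f$, which says that $n_s(\zeta^k-y^k)$ is constant. Since $\zeta^k\in L^2$, we get $\zeta^k=y^k(1-1/n_s)$.

Finally, Eq.~\eqref{orth} implies $My+\int(n_s-1)\zeta=O(\delta N)$. The average of its square tends to zero, so
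\[
0=My^k+\int(n_s-1)\zeta^k=M^\star y^k .
\]
Thus all $z^k$ vanish, which contradicts Eq.~\eqref{nonzero}.

This proves the claim, and Eq.~\eqref{morawetz} then gives Eq.~\eqref{goal}. The value of the limit follows from Eq.~\eqref{Psplit}: $P=P_{v_\infty}+O(\delta^2)=M^\star v_\infty+O(\delta^2)$. For the kick, $\delta^2=Mv_0^2/2$ and $P=Mv_0$, which yields Eq.~\eqref{law}. \qed

\section{Motion in three dimensions}\label{app:3d}

Let $\delta=|v_0|\le1$ and $W=\psi/\phi=1+\alpha+i\beta$. Equation~\eqref{split} and the Sobolev inequality give, for all times,
\begin{equation}\label{b3}
|v|+\|\nabla W\|_2+\|W-1\|_6+\|\rho\|_2\le C\delta .
\end{equation}
From $2\alpha=\rho-|W-1|^2$ we get $|\alpha|\le\max(|\rho|,|W-1|^2)$. Together with $|\alpha|\le|W-1|$, this gives $\alpha^4\le|\rho||W-1|^3+|W-1|^6$. Hence $\|\alpha^2\|_2\le C\delta^2$.

\emph{Momentum balance.} The quantity $Mv+\int{\rm Im}[(\psi^*-1)\partial_1\psi]$ is conserved. In terms of $W$,
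\[
Mv_0=Mv+\int(n_s-1)\partial_1\beta+\int n_s(\alpha\,\partial_1\beta-\beta\,\partial_1\alpha).
\]
In the last integral, the part proportional to $n_s-1\in L^3$ is $O(\delta^2)$ by H\"older's inequality. The rest is $2\int\alpha\,\partial_1\beta=\int(\rho-\alpha^2)\partial_1\beta=O(\delta^2)$, because $\int\beta^2\partial_1\beta=0$. Thus
\begin{equation}\label{mom3}
\int(n_s-1)\partial_1\beta=M(v_0-v)+O(\delta^2).
\end{equation}

\emph{Backflow.} Let $\chi\in\dot H^1$ be the maximizer in Eq.~\eqref{mass}. It satisfies
\begin{equation}\label{chi}
\int n_s\nabla\chi\cdot\nabla f=\int(n_s-1)\partial_1f\quad(f\in\dot H^1),\qquad \int(n_s-1)\partial_1\chi=M^\star-M .
\end{equation}
Hence $\nabla^2\chi=\nabla\cdot[(n_s-1)({\bm e}_1-\nabla\chi)]$. The field in brackets lies in $L^{6/5}$, so $\chi\in L^2$ by the Hardy-Littlewood-Sobolev inequality. Elliptic regularity gives $\chi\in H^2$, and in particular $\nabla\chi\in L^3$.

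Define $\mathcal D(t)=\int\chi\,n_s\rho$, which is $O(\delta)$ by Eq.~\eqref{b3}. The continuity equation gives
\[
\dot{\mathcal D}=\int n_s\nabla\chi\cdot(\nabla\beta+\alpha\nabla\beta-\beta\nabla\alpha)-v\int(n_s-1+n_s\rho)\,\partial_1\chi .
\]
The quadratic terms are $O(\delta^2)$. Using Eqs.~\eqref{chi} and \eqref{mom3}, we find
\[
\dot{\mathcal D}=Mv_0-M^\star v+O(\delta^2).
\]
Integration over $I$ proves Eq.~\eqref{drift}.

\emph{Mean square force.} Let $M\notin\cX$. We claim that
\begin{equation}\label{force}
\frac{1}{\delta^2|I|}\int_I\dot v^2\,dt\to0\qquad\text{as }\delta\to0\text{ and }|I|\to\infty .
\end{equation}
Take any sequence of kicks and intervals with $\delta_j\to0$ and $|I_j|\to\infty$. Apply Lemma~\ref{lem:avg} to $(\alpha,\rho)\in\dot H^1\times L^2$, with $\lambda_j=\delta_j^2|I_j|$. Since $\|\rho-2\alpha\|_3\le C\delta^2$, the limit vectors satisfy $\rho^k=2\alpha^k$. Therefore $a^k=\phi\alpha^k$ obeys $\sum_k\|a^k\|_{H^1}^2<\infty$.

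Put $a=\phi\alpha$ and $\tilde a=\phi\beta$. For $f\in C_c^\infty$ let $\pi_f=\langle L_-f,\tilde a\rangle+v\langle f,\partial_1\phi\rangle$. The terms omitted from Eq.~\eqref{lin} are $v\,\partial_1(a+i\tilde a)$ and terms quadratic or cubic in $(a,\tilde a)$. By the $L^6$ bound in Eq.~\eqref{b3},
\[
\dot a_f=\pi_f+O(\delta^2),\qquad \dot\pi_f=-a_{\cT f}+O(\delta^2),\qquad M\dot v=2\langle\phi\,\partial_1V,a\rangle+O(\delta^2).
\]
Here $a_f$, $a_{\cT f}$ and $\langle\phi\,\partial_1V,a\rangle$ are bounded functionals of $\alpha\in\dot H^1$, and $\pi_f=O(\delta)$.

Integrate $\frac{d}{dt}(a_f\pi_g-a_g\pi_f)$ over $I_j$ and divide by $\lambda_j$. The boundary terms are $O(1/|I_j|)$ and the errors are $O(\delta_j)$. We obtain Eq.~\eqref{comm}, so all $a^k$ vanish by Lemma~\ref{lem:rigid}. The normalized average of $\langle\phi\,\partial_1V,a\rangle^2$ then tends to zero along the subsequence. Since the sequence was arbitrary, Eq.~\eqref{force} follows.

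\emph{Conclusion.} Let $\bar v(t)$ be the mean of $v$ over $[t,t+S]$. Then $|v-\bar v|^2\le S\int_t^{t+S}\dot v^2$. Equation~\eqref{drift} gives $|\bar v-Mv_0/M^\star|\le C\delta(S^{-1}+\delta)$. First choose $S$ large. Then choose $\delta_0$ small and $T_0\ge S$ large, and apply Eq.~\eqref{force} on the interval $I+[0,S]$. This proves Eq.~\eqref{rms}. \qed

\section{Derivation of the oscillation bound}\label{app:osc}

We use spectral moments, as in the sum rule approach to collective modes~\cite{Stringari}. By smooth dependence on the data, $R(t)$ is the velocity in Eq.~\eqref{wave} for $v(0)=1$, $q(0)=0$ and $\dot q(0)=s$. Let $\mu_M$ be the spectral measure of $s$ for $\cA_M$. Then $q=\cA_M^{-1/2}\sin(t\cA_M^{1/2})s$, and
\[
R(t)=1-\frac1M\int\frac{1-\cos(t\sqrt\lambda)}{\lambda}\,d\mu_M(\lambda).
\]
The limit of $F$ at $0$ from the left is $F(0^-)=\sup_q[2\langle s,q\rangle-\langle q,\cA q\rangle]$. Substitute $L_+^{1/2}q=-\sqrt2\,\phi\theta$ and use Eq.~\eqref{Lid}. The supremum becomes that of Eq.~\eqref{mass}, so $F(0^-)=M^\star-M$. Equation~\eqref{FM} then gives $\int d\mu_M/(M\lambda)=1-M/M^\star$. Therefore
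\begin{equation}\label{spectral}
R(t)=\int\cos(t\sqrt\lambda)\,d\sigma(\lambda),
\end{equation}
where the probability measure $\sigma$ has an atom of weight $M/M^\star$ at $\lambda=0$ and equals $d\mu_M/(M\lambda)$ for $\lambda>0$. In particular $|R|\le1$. For $M\notin\cX$, Lemma~\ref{lem:spec} and the Riemann-Lebesgue lemma give $R(t)\to M/M^\star$.

By Eq.~\eqref{Lid}, $\|s\|^2=\kappa$ and $\langle s,\cA s\rangle=\int n_s|\nabla\partial_1V|^2=\kappa^2/\Mcl$. Hence
\[
\int\lambda\,d\sigma=\frac\kappa M,\qquad \int\lambda^2d\sigma=\frac\kappa M\,\Omega^2,\qquad
\int\Big(1-\frac{\lambda}{\Omega^2}\Big)^2d\sigma=\frac{M}{M+\Mcl}.
\]
For real $z$, the identity $\cos(\pi z/2)=\frac12(1-z^2)\int_{-\pi/2}^{\pi/2}\cos\tau\cos(z\tau)\,d\tau$ shows that $|\cos(\pi z/2)|\le|1-z^2|$. Using also $|\sin jx|\le j|\sin x|$, we get
\[
1-(-1)^j\cos(j\pi z)=2\sin^2\frac{j\pi(1-z)}2\le2j^2\cos^2\frac{\pi z}2\le2j^2(1-z^2)^2 .
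\]
Put $z=\sqrt\lambda/\Omega$ and integrate against $\sigma$. This is Eq.~\eqref{osc}.

If $\Mcl>(2j^2-1)M$, the numbers $R(0),R(\pi/\Omega),\dots,R(j\pi/\Omega)$ are nonzero and alternate in sign. The values of $v/v_0$ at these times do the same once $v_0$ is small enough. \qed

\end{document}
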